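\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Kor}[Thm]{Corollary}
\newtheorem{Assumption}[Thm]{General Assumptions}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}

\title{Vector bundles and stable $\mathbb{A}^{1}$-contractibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a smooth affine variety with a rational point over a field of characteristic $0$. We prove that $X$ is stably $\A^{1}$-contractible if and only if, for all smooth affine $Y$ and all $m \geq 1$, every vector bundle over $X \times Y \times \partial\Delta^{m}$ is extended from $Y \times \partial\Delta^{m}$. If the rational motive of $X$ is trivial, it is enough to consider vector bundles over $X \times Y$. We also prove, with no assumption on the motive, that a complex variety $X$ must be acyclic if stably free vector bundles over $X \times Y$ are always extended from $Y$.
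\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of D. Quillen and A. A. Suslin, every algebraic vector bundle over an affine space is trivial. H. Lindel proved the relative form of this theorem: if $Y$ is smooth and affine over a field, then every vector bundle over $\A^{n} \times Y$ is extended from $Y$ (cf. \cite{L}). One would like to know whether such statements persist for varieties which merely resemble affine space. Two notions of resemblance have been studied in detail.

The first one is topological. The generalized Serre question asks whether a topologically contractible smooth affine complex variety can only carry trivial vector bundles (cf. \cite[Question 6]{AO}). M. Koras and P. Russell raised it for the threefolds named after them (cf. \cite[Question 7.12]{KR}). A positive answer was given by M. P. Murthy for the threefolds of the first kind (cf. \cite{M}), by M. Hoyois, A. Krishna and P. A. {\O}stv{\ae}r for those of the second kind (cf. \cite{HKO}) and by T. Syed for a family of the third kind (cf. \cite{Sy2}). H. Liu and B. Roy then treated all rationally connected contractible affine threefolds, and in particular all Koras-Russell threefolds (cf. \cite{LR}).

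The second notion is motivic. A smooth variety is \emph{stably $\A^{1}$-contractible} if it is equivalent to a point in the stable motivic homotopy category $\SH(k)$. Koras-Russell threefolds of the first and second kind have this property (cf. \cite[Theorem 4.2]{HKO}). It forces the Chow groups and Chow-Witt groups to vanish in positive degrees, and the computations in \cite{Sy2} verify necessary conditions of this type. Over algebraically closed fields and in dimensions $\leq 4$, classification theorems show that stably $\A^{1}$-contractible affine varieties have only trivial vector bundles (cf. \cite[Corollary 3.21]{Sy1} and the accompanying discussion). We know of no earlier result which leads back from vector bundles to the motivic homotopy type. The bundles over $X$ alone cannot do this, as the example $X = \Gm$ shows. So we ask the following question.\\

\noindent\textbf{Question 1.} Which smooth affine varieties $X$ can replace $\A^{n}$ in Lindel's theorem?\\

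It turns out that the relative Serre problem and the problem of stable $\A^{1}$-contractibility are the same problem, in every dimension. Let
\[
\partial\Delta^{m} := \{t_{0} + \dots + t_{m} = 1,\ t_{0} \cdots t_{m} = 0\} \subset \A^{m+1}_{k}
\]
be the boundary of the algebraic $m$-simplex. Our main result is the following (cf. Theorems \ref{Polyhedra} and \ref{Smooth}).\\

\noindent\textbf{Theorem 2.} Let $X$ be a smooth affine variety with a rational point over a field $k$ of characteristic $0$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $X$ is stably $\A^{1}$-contractible.
\item[(ii)] For every smooth affine $k$-scheme $Y$ and every $m \geq 1$, every vector bundle over $X \times Y \times \partial\Delta^{m}$ is extended from $Y \times \partial\Delta^{m}$.
\item[(iii)] For every smooth affine $k$-scheme $Y$, every vector bundle over $X \times Y$ is extended from $Y$; and $X$ has the rational motive of a point.
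\end{itemize}

In particular, all vector bundles over such a variety $X$ are trivial, whatever its dimension. The passage from (iii) to (i) rests on the next result, which needs no hypothesis on the motive (cf. Theorem \ref{Smooth}).\\

\noindent\textbf{Theorem 3.} Let $X$ be as in Theorem 2. Assume that, for every smooth affine $k$-scheme $Y$, every stably free vector bundle over $X \times Y$ is extended from $Y$. Then $X$ has the motive of a point with $\mathbb{Z}/n\mathbb{Z}$-coefficients for all $n \geq 1$. If $k \subset \mathbb{C}$, then $\widetilde{H}_{*}(X(\mathbb{C}),\mathbb{Z}) = 0$.\\

Thus a topological hypothesis is \emph{necessary} for the relative form of the generalized Serre question. R. G. Swan found a regular ring $A$ with a projective $A[t,t^{-1}]$-module which is not extended from $A$ (cf. \cite{Sw}). Theorem 3 shows that this phenomenon occurs not only for $\Gm$, but for every smooth affine complex variety which is not acyclic.

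The difficulty in Theorem 3 is that bundles over smooth varieties only give access to the stable cohomotopy of $X$ in bidegrees $(a,b)$ with $a > 2b$ or on the line $a = 2b$. In the range $a > 2b$ the motivic cohomology and the $K$-theory of any smooth variety vanish. We show that cohomotopy in this range still detects all torsion information (cf. Theorem \ref{Line}).\\

\noindent\textbf{Theorem 4.} Let $E \in \SH(k)$ be compact. Assume that for every smooth affine $Y$ one has $E^{a,b}(Y) = 0$ as soon as $a - 2b$ is large enough. Then multiplication by any non-zero integer is an automorphism of $E$.\\

The implication from (i) to (ii) is a fairly direct application of the $\mathbb{P}^{1}$-Freudenthal theorem of A. Asok, T. Bachmann and M. J. Hopkins (cf. \cite{ABH}). The main novelty lies in the converse statements. The proof of Theorem 4 uses the grading by $a - 2b$ as in \cite{BKWX}. It also borrows an idea from the work of H. R. Margolis and D. C. Ravenel on maps into finite spectra (cf. \cite{Ma}, \cite{Ra}): operations of large degree act trivially on a finite object, but freely on cobordism.

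Two limitations should be stated. First, we do not decide which topologically contractible varieties satisfy the conditions of Theorem 2, so the generalized Serre question itself is not settled here. Secondly, we cannot drop the hypothesis on the rational motive from (iii) in general. By Theorem 3, the first half of (iii) implies that the reduced rational motive of $X$ has zero $\ell$-adic realization. The second half is therefore automatic if the conservativity conjecture holds, and it is automatic unconditionally for motives of abelian type (cf. \cite{W}).

\section{Preliminaries}

In this section we fix notation and state the results from the literature on which the proofs depend.

\begin{Assumption}
Throughout the paper,
\begin{itemize}
\item $k$ is a field of characteristic $0$, and smooth $k$-schemes are separated and of finite type;
\item $X$ is a connected smooth affine $k$-scheme with a base point $x \in X(k)$.
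\end{itemize}
\end{Assumption}

\begin{Def}
Let $S$ be an affine $k$-scheme. A vector bundle over $X \times S$ is \emph{extended} from $S$ if it is isomorphic to the pullback of its restriction to $\{x\} \times S$. We call $X$ \emph{stably $\A^{1}$-contractible} if $\Sigma^{\infty}(X,x) = 0$ in $\SH(k)$.
\end{Def}

Let $\Delta^{m} = \{t_{0} + \dots + t_{m} = 1\} \subset \A^{m+1}_{k}$. For a subcomplex $K$ of the $m$-simplex, let $k[K]$ be the quotient of its Stanley-Reisner ring by $t_{0} + \dots + t_{m} - 1$. Then $|K| = Spec(k[K])$ is the corresponding union of faces of $\Delta^{m}$. For two subcomplexes one has a Milnor square
\begin{equation}\label{Milnor}
k[K \cup K'] = k[K] \times_{k[K \cap K']} k[K'].
\end{equation}
Indeed, this holds for the Stanley-Reisner rings, and $t_{0} + \dots + t_{m} - 1$ is a non-zero divisor in these graded rings. The square remains cartesian after tensoring with any $k$-algebra. For a vector bundle $V$ over an affine scheme $U$, let $\Aut(V)_{\bullet}$ be the simplicial group of automorphisms of the pullbacks of $V$ to $U \times \Delta^{\bullet}$. By (\ref{Milnor}), simplicial maps $K \rightarrow \Aut(V)_{\bullet}$ are the same as automorphisms of the pullback of $V$ to $U \times |K|$.

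We work in the $\infty$-category of motivic spaces over $k$ (cf. \cite{MV}). We write $T = \mathbb{P}^{1} \simeq S^{2,1}$, and we recall that $\A^{n} \setminus 0 \simeq S^{2n-1,n}$. Powers of pointed spaces and of spectra are smash powers, and $[-,-]$ denotes pointed or stable homotopy classes. The sphere spectrum is $\Sph$ and the Hopf map is $\eta: S^{1,1} \rightarrow \Sph$. For $E \in \SH(k)$ we put $E^{a,b}(Y) = [\Sigma^{\infty}Y_{+},\Sigma^{a,b}E]$. Motives are identified with $\HZ$-modules (cf. \cite{RO}). The following facts are standard.
\begin{itemize}
\item[(F1)] If $\mathcal{W}$ is a compact pointed motivic space, then $[\Sigma^{\infty}\mathcal{W},\Sigma^{\infty}\mathcal{B}] = \mathrm{colim}_{r}\,[T^{r} \wedge \mathcal{W}, T^{r} \wedge \mathcal{B}]$ for all pointed $\mathcal{B}$ (cf. \cite{V}).
\item[(F2)] For such a space $\mathcal{W}$ there is an integer $e$ such that $\Map_{*}(\mathcal{W},\mathcal{B})$ is $(c-e)$-connected whenever $\mathcal{B}$ is $c$-connected. For $\mathcal{W} = Y_{+}$ one can take $e = \dim Y$, and the property passes to finite colimits and retracts.
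\item[(F3)] The spectra $\Sigma^{a,b}\Sigma^{\infty}Y_{+}$ with $Y$ smooth affine are compact generators of $\SH(k)$. Every compact spectrum $E$ has a strong dual $DE$, which is again compact (cf. \cite{Ri}).
\item[(F4)] The homotopy $t$-structure on $\SH(k)$ is non-degenerate and compatible with smash products, and compact spectra are bounded below. The spectra $\HZ$ and $\MGL$ are connective, and $\underline{\pi}_{0}(\HZ) = \underline{\pi}_{0}(\Sph)/\eta$ (cf. \cite{Mo}, \cite{H}).
\end{itemize}

\begin{Def}
Let $\mathcal{X}$ and $\mathcal{B}$ be pointed motivic spaces. We call $\mathcal{B}$ \emph{$\mathcal{X}$-null} if the internal pointed mapping space $\underline{\Map}_{*}(\mathcal{X},\mathcal{B})$ is contractible. Equivalently, $\Map_{*}(\mathcal{X} \wedge Y_{+},\mathcal{B})$ is contractible for all smooth affine $Y$.
\end{Def}

The link with vector bundles is the affine representability theorem, which we state in combination with Lindel's theorem.

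\begin{Thm}[{\cite[Theorems 5.1.3 and 5.2.3]{AHW1}}]\label{Rep}
Let $U$ be a smooth affine $k$-scheme. Then $\pi_{0}\Map(U,BGL_{n})$ is the set of isomorphism classes of vector bundles of rank $n$ over $U$. The loop space of $\Map(U,BGL_{n})$ at a bundle $V$ is $\Aut(V)_{\bullet}$. These identifications are natural in $U$.
\end{Thm}

For $n \geq 2$ there is a fiber sequence of motivic spaces
\begin{equation}\label{Fiber}
\A^{n} \setminus 0 \rightarrow BGL_{n-1} \rightarrow BGL_{n}
\end{equation}
(cf. \cite{AHW2}). The space $BGL = \mathrm{colim}_{n}\, BGL_{n}$ is a retract of $\mathbb{Z} \times BGL \simeq \Omega^{\infty}\mathrm{KGL}$ (cf. \cite{MV}, \cite{V}).

Following \cite{ABH}, let $O(S^{a,b})$ be the class of pointed motivic spaces generated by the spaces $S^{a,b} \wedge Y_{+}$, with $Y$ smooth, under colimits and cofiber extensions. This class is stable under smashing with any pointed space. It is contained in $O(S^{a',b'})$ if $b \geq b'$ and $a - b \geq a' - b'$, and its members are $(a-b-1)$-connected.

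\begin{Thm}[{\cite[Theorem 1]{ABH}}]\label{Freudenthal}
Let $\mathcal{B} \in O(S^{a,b})$ with $a - b \geq 2$ and $b \geq 2$. Then the fiber of $\mathcal{B} \rightarrow \Omega^{2,1}\Sigma^{2,1}\mathcal{B}$ lies in $O(S^{a',2b})$, where $a' = \min(2a-1,a+2b-1)$.
\end{Thm}

We abbreviate $\mathcal{C}_{c} = O(S^{c+2,2})$. For $c \geq 2$ and $\mathcal{B} \in \mathcal{C}_{c}$, the fiber in Theorem \ref{Freudenthal} lies in $O(S^{c+5,4}) \subset \mathcal{C}_{c+1}$. Note also that $\A^{n} \setminus 0 \in \mathcal{C}_{2}$ for $n \geq 3$.

Finally, we need some facts on algebraic cobordism. We grade $\MGL_{2*,*}(F)$ by placing $\MGL_{2q,q}(F)$ in degree $q$.

\begin{Thm}[{\cite{H}, \cite[Appendix B]{BKWX}, \cite[Section 6]{NSO}}]\label{Cobordism}
The following statements hold.
\begin{itemize}
\item[(a)] $\MGL^{a,b}(Y) = 0$ for $Y$ smooth and $a > 2b$.
\item[(b)] $\MGL_{2*,*}(\Sph)$ is the Lazard ring $\mathbb{L} = \mathbb{Z}[a_{1},a_{2},\dots]$, with $a_{i}$ in degree $i$, and $\MGL/(a_{1},a_{2},\dots) \simeq \HZ$.
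\item[(c)] The $\MGL$-module $\MGL \wedge \MGL$ is a direct sum of modules $\Sigma^{2i,i}\MGL$, one of which is given by the unit. The pair $(\mathbb{L},\MGL_{2*,*}(\MGL))$ is the Hopf algebroid of formal group laws and strict isomorphisms. For every spectrum $F$, the module $\MGL_{2*,*}(F)$ is a graded comodule over it, naturally in $F$ and compatibly with external products.
\end{itemize}
\end{Thm}

We call a spectrum \emph{finite pure} if it is obtained from spheres $S^{2i,i}$, $i \in \mathbb{Z}$, by finitely many extensions. Such spectra are stable under duals and smash products. The spectrum $\MGL$ is the colimit of a sequence $\Sph = W_{0} \rightarrow W_{1} \rightarrow \dots$, where $W_{j}$ is the Thom spectrum of the tautological bundle over the Grassmannian $Gr(j,2j)$, desuspended by $S^{2j,j}$. Filtering the Grassmannian by open unions of Schubert cells and using homotopy purity, one sees that $W_{j}$ and $W_{j}/\Sph$ are finite pure.

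We call a spectrum $F$ \emph{free} if $\MGL \wedge F$ is a direct sum of modules $\Sigma^{2i,i}\MGL$. Finite pure spectra are free by Theorem \ref{Cobordism}(a). The spectra $\MGL$ and $\overline{M} := \MGL/\Sph$ are free by Theorem \ref{Cobordism}(c). Smash products of free spectra are free.

\section{Results}

We first compare stable triviality with maps into the spaces $BGL_{n}$ and deduce the equivalence of (i) and (ii) in Theorem 2. We then prove Theorem 4 and use it to handle smooth bases.

\begin{Thm}\label{Null}
For a compact pointed motivic space $\mathcal{X}$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\Sigma^{\infty}\mathcal{X} = 0$.
\item[(b)] $BGL_{n}$ is $\mathcal{X}$-null for all $n \geq 1$.
\item[(c)] $\Omega BGL_{n}$ is $\mathcal{X}$-null for all sufficiently large $n$.
\end{itemize}
\end{Thm}

\begin{proof}
Assume (a). By (F1), the identity of $T^{r} \wedge \mathcal{X}$ is null-homotopic for some $r$, so $T^{r} \wedge \mathcal{X}$ is contractible. We claim that every space in $\mathcal{C}_{2}$ is $(T^{j} \wedge \mathcal{X})$-null for $0 \leq j \leq r$. This is clear for $j = r$. Assume it for $j+1$ and let $\mathcal{B} \in \mathcal{C}_{2}$. Put $\mathcal{B}_{0} = \mathcal{B}$ and define $\mathcal{B}_{i+1}$ by the fiber sequence
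\[
\mathcal{B}_{i+1} \rightarrow \mathcal{B}_{i} \rightarrow \Omega^{2,1}\Sigma^{2,1}\mathcal{B}_{i}.
\]
Theorem \ref{Freudenthal} gives $\mathcal{B}_{i} \in \mathcal{C}_{i+2}$. The space $\Sigma^{2,1}\mathcal{B}_{i}$ lies in $\mathcal{C}_{2}$ and is therefore $(T^{j+1} \wedge \mathcal{X})$-null. So the third term of the sequence is $(T^{j} \wedge \mathcal{X})$-null, and we obtain
\[
\Map_{*}(T^{j} \wedge \mathcal{X} \wedge Y_{+},\mathcal{B}) \simeq \Map_{*}(T^{j} \wedge \mathcal{X} \wedge Y_{+},\mathcal{B}_{i})
\]
for all $i$ and all smooth affine $Y$. By (F2), the connectivity of the right-hand side tends to infinity with $i$. Hence the left-hand side is contractible, which proves the claim.

In particular, $\A^{n+1} \setminus 0$ is $\mathcal{X}$-null for $n \geq 2$. By (\ref{Fiber}), the maps
\[
\pi_{i}\Map_{*}(\mathcal{X} \wedge Y_{+},BGL_{n}) \rightarrow \pi_{i}\Map_{*}(\mathcal{X} \wedge Y_{+},BGL_{n+1})
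\]
have trivial kernel for $i \geq 0$ and $n \geq 2$. By compactness, the colimit over $n$ is $\pi_{i}\Map_{*}(\mathcal{X} \wedge Y_{+},BGL)$. It is trivial by (a), because $BGL$ is a retract of $\Omega^{\infty}\mathrm{KGL}$. So $BGL_{n}$ is $\mathcal{X}$-null for $n \geq 2$. The same follows for $BGL_{1}$, which is a retract of $BGL_{2}$. This proves (b).

Clearly (b) implies (c). Now assume (c). Looping (\ref{Fiber}) shows that $\Omega(\A^{n} \setminus 0)$ is $\mathcal{X}$-null for large $n$. Let $Y$ be smooth affine and let $\alpha \in [\Sigma^{\infty}\mathcal{X} \wedge Y_{+},S^{a,b}]$. Choose $j \geq 0$ so large that $n := b + j$ and $i := 2b + j - 1 - a$ are positive. Then $S^{i} \wedge \Gm^{j} \wedge S^{a,b} \simeq S^{2n-1,n}$. By (F1), for all large $r$ the class $\alpha$ is represented by a pointed map
\[
T^{r} \wedge S^{i} \wedge \Gm^{j} \wedge Y_{+} \wedge \mathcal{X} \rightarrow \A^{n+r} \setminus 0.
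\]
Since $i \geq 1$, this map is null-homotopic for large $r$. Thus $\alpha = 0$. By (F3), it follows that $D\Sigma^{\infty}\mathcal{X} = 0$ and hence $\Sigma^{\infty}\mathcal{X} = 0$.
\end{proof}

This already describes the stable equivalences between smooth affine schemes in terms of matrices.

\begin{Kor}
A morphism $f: U \rightarrow U'$ of smooth affine $k$-schemes becomes an equivalence in $\SH(k)$ if and only if
\[
f^{*}: GL_{n}(U' \times Y \times \Delta^{\bullet}) \rightarrow GL_{n}(U \times Y \times \Delta^{\bullet})
\]
is a weak equivalence of simplicial groups for all $n$ and all smooth affine $Y$.
\end{Kor}

\begin{proof}
Let $\mathcal{X}$ be the cofiber of $U_{+} \rightarrow U'_{+}$. The fiber of $\Map(U' \times Y,BGL_{n}) \rightarrow \Map(U \times Y,BGL_{n})$ over the trivial bundle is $\Map_{*}(\mathcal{X} \wedge Y_{+},BGL_{n})$. By Theorem \ref{Rep}, the induced map of loop spaces is $f^{*}$. So the stated condition follows from (b) in Theorem \ref{Null} and implies (c).
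\end{proof}

\begin{Thm}\label{Polyhedra}
If $X$ is stably $\A^{1}$-contractible, then every vector bundle over $X \times Y \times |K|$ is extended from $Y \times |K|$, for every smooth affine $Y$ and every finite simplicial complex $K$. Conversely, if this holds for the complexes $K = \partial\Delta^{m}$ and for all bundles of sufficiently large rank, then $X$ is stably $\A^{1}$-contractible.
\end{Thm}

\begin{proof}
We may assume that $Y$ is connected. For a vector bundle $V$ over $Y$ with pullback $V_{X}$ to $X \times Y$, put
\[
G(V)_{\bullet} = \ker\big(x^{*}: \Aut(V_{X})_{\bullet} \rightarrow \Aut(V)_{\bullet}\big).
\]
The map $x^{*}$ is a split surjection of simplicial groups. So $G(V)_{\bullet}$ is a Kan complex and is the homotopy fiber of $x^{*}$.

Assume that $X$ is stably $\A^{1}$-contractible. Evaluation at $x$ is a morphism of Nisnevich sheaves $\underline{\Map}(X,BGL_{n}) \rightarrow BGL_{n}$. Its target is connected, and its fiber over the base point is contractible by Theorem \ref{Null}. It is therefore an equivalence. Theorem \ref{Rep} now has two consequences, for every smooth affine $Y$:
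\begin{itemize}
\item[1)] every vector bundle over $X \times Y$ is extended from $Y$;
\item[2)] $G(V)_{\bullet}$ is contractible for every vector bundle $V$ over $Y$.
\end{itemize}
Let $\mathcal{E}$ be a vector bundle over $X \times Y \times |K|$ and let $\mathcal{E}_{0}$ be the pullback of its restriction along $x$. Call an isomorphism $\mathcal{E}_{0} \rightarrow \mathcal{E}$ \emph{normalized} if it restricts to the identity along $x$. Any isomorphism can be normalized by composing it with an automorphism of $\mathcal{E}_{0}$. We construct a normalized isomorphism by induction on the number of simplices of $K$.

Write $K = K' \cup \sigma$, where $\sigma$ is a maximal simplex and $K' \cap \sigma = \partial\sigma$. By induction there is a normalized isomorphism $\varphi'$ over $|K'|$. By 1), applied to $Y \times |\sigma|$, there is a normalized isomorphism $\varphi_{\sigma}$ over $|\sigma|$. By Lindel's theorem, $\mathcal{E}_{0}$ is over $|\sigma|$ the pullback of a bundle $V$ over $Y$. Hence $\varphi_{\sigma}^{-1}\varphi'$ defines a simplicial map $\partial\sigma \rightarrow G(V)_{\bullet}$. By 2), it extends to a map $g: \sigma \rightarrow G(V)_{\bullet}$. The isomorphisms $\varphi'$ and $\varphi_{\sigma}g$ agree over $|\partial\sigma|$, so they glue by (\ref{Milnor}). This proves the first statement.

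For the converse, let $n$ be large and put $G_{\bullet} = G(\mathcal{O}_{Y}^{n})_{\bullet}$ and $H_{\bullet} = GL_{n}(X \times Y \times \Delta^{\bullet})$. By Theorem \ref{Rep}, we have $G_{\bullet} \simeq \Map_{*}(X \wedge Y_{+},\Omega BGL_{n})$. By Theorem \ref{Null}, it thus suffices to show that every simplicial map $g: \partial\Delta^{j} \rightarrow G_{\bullet}$ with $j \geq 1$ extends to $\Delta^{j}$.

Write $\partial\Delta^{j+1} = \Lambda \cup \Delta^{j}$, where $\Lambda$ is a horn and $\Lambda \cap \Delta^{j} = \partial\Delta^{j}$. Milnor patching of two trivial bundles along $g$ gives a vector bundle of rank $n$ over $X \times Y \times \partial\Delta^{j+1}$ (cf. \cite[\S 2]{Mi}). Its restriction along $x$ is trivial. It is extended by assumption, so it is trivial. Hence $g$ is the product of the restrictions of maps $g_{1}: \Lambda \rightarrow H_{\bullet}$ and $g_{2}: \Delta^{j} \rightarrow H_{\bullet}$. As $H_{\bullet}$ is a Kan complex, $g_{1}$ extends to $\Delta^{j+1}$ and in particular to the face $\Delta^{j}$. So $g$ extends to a map $\tilde{g}: \Delta^{j} \rightarrow H_{\bullet}$. Then $\tilde{g} \cdot (x^{*}\tilde{g})^{-1}$ is an extension of $g$ with values in $G_{\bullet}$.
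\end{proof}

Theorem \ref{Polyhedra} proves the equivalence of (i) and (ii) in Theorem 2, and it shows that (i) implies (iii). We now turn to Theorem 4, for which we need two lemmas.

\begin{Lem}\label{Eta}
Let $E \in \SH(k)$ be compact. If $\eta$ acts nilpotently on $E$ and $\HZ \wedge E = 0$, then $E = 0$.
\end{Lem}

\begin{proof}
Otherwise $E$ has a lowest non-zero homotopy module $\pi$ by (F4). The homotopy module of $\HZ \wedge E$ in the same degree is $\pi/\eta\pi$. So $\pi = \eta\pi = \eta^{N}\pi$ for all $N$, and $\pi = 0$.
\end{proof}

Fix a prime $p$ and let $\mathbb{L} \rightarrow \Fp$ classify the additive formal group law. For $F \in \SH(k)$ we consider the graded vector space
\[
h(F) := \Fp \otimes_{\mathbb{L}} \MGL_{2*,*}(F).
\]
If $F$ is free, the external product $h(F) \otimes h(F') \rightarrow h(F \wedge F')$ is an isomorphism for every $F'$. We put $B = h(\MGL)$ and $\overline{B} = h(\overline{M}) = B/\Fp$.

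\begin{Lem}\label{Operator}
For every $t \geq 1$ there is a natural endomorphism $P$ of $h$ which lowers degrees by $p^{t} - 1$ and has the following properties:
\begin{itemize}
\item[(a)] $P$ satisfies the Leibniz rule for external products.
\item[(b)] For no $N \geq 1$ does the projection $B \otimes \overline{B}^{\otimes (N-1)} \rightarrow \overline{B}^{\otimes N}$ have a linear section which commutes with $P$.
\end{itemize}
\end{Lem}

\begin{proof}
The series $\theta(z) = z + \varepsilon z^{p^{t}}$ is a strict automorphism of the additive formal group law over $\Fp[\varepsilon]/(\varepsilon^{2})$. It is homogeneous if $\varepsilon$ has degree $p^{t} - 1$. Through the coaction of Theorem \ref{Cobordism}(c) it induces a natural automorphism $1 + \varepsilon P$ of $h(F) \otimes \Fp[\varepsilon]/(\varepsilon^{2})$ which respects external products. This defines $P$ and proves (a).

The ring $B$ classifies strict isomorphisms from the additive law to an arbitrary law over $\Fp$-algebras. So $B = \Fp[b_{1},b_{2},\dots]$, with universal isomorphism $g(z) = z + \sum_{i \geq 1} b_{i}z^{i+1}$. The automorphism $1 + \varepsilon P$ is given by precomposition with $\theta$ or with $\theta^{-1}$, depending on conventions. After changing the sign of $P$ if necessary, $P$ is thus the derivation of $B$ which acts on the coefficients of $g$ by
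\[
Pg(z) = z^{p^{t}}g'(z).
\]
It follows that $P^{p}g = z^{p^{t+1}}(d/dz)^{p}g = 0$. Since $P^{p}$ is a derivation, $P^{p} = 0$ on $B$. Moreover, $b := b_{p^{t}-1}$ satisfies $P(b) = 1$. If $u \in B$ and $P^{i+1}(u) = 0$ with $i < p$, then $P^{i}$ kills $u - P^{i}(u)b^{i}/i!$. This shows that $B = \sum_{i < p} \ker(P)\,b^{i}$, and applying powers of $P$ shows that the sum is direct. Hence $B$ is a free module over $R := \Fp[P]/(P^{p})$.

The ring $R$ is a Hopf algebra with $P$ primitive, so the tensor product of a free $R$-module with any $R$-module is free. Therefore the middle term of the exact sequence
\[
0 \rightarrow \overline{B}^{\otimes (N-1)} \rightarrow B \otimes \overline{B}^{\otimes (N-1)} \rightarrow \overline{B}^{\otimes N} \rightarrow 0
\]
is free. If this sequence splits, then $\overline{B}^{\otimes (N-1)}$ is projective. For $N \geq 2$, the sequence for $N - 1$ then splits as well. Continuing in this way, we find that the trivial $R$-module $\Fp$ is projective, which is false. This proves (b).
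\end{proof}

We say that a spectrum $E$ \emph{has a vanishing line} if for every smooth affine $Y$ there is an integer $s_{0}$ such that $E^{2q+s,q}(Y) = 0$ for all $q \in \mathbb{Z}$ and all $s \geq s_{0}$.

\begin{Thm}\label{Line}
Let $E \in \SH(k)$ be a compact spectrum with a vanishing line. Then $\eta$ acts nilpotently on $E$, and $E/p = 0$ for every prime $p$.
\end{Thm}

\begin{proof}
Let $F$ be any spectrum with a vanishing line. Consider the spectra $C$ for which there is an $s_{0}$ such that
\begin{equation}\label{Vanishing}
[C,\Sigma^{2q+s,q}F] = 0 \quad \text{for all } q \in \mathbb{Z} \text{ and } s \geq s_{0}.
\end{equation}
They form a thick subcategory which is stable under all $\Sigma^{a,b}$. By (F3), it contains all compact spectra. By duality, the smash product of $F$ with a compact spectrum has a vanishing line again. Taking $C = F = E$, $q = -N$ and $s = N$ in (\ref{Vanishing}), we see that $\eta^{N}$ acts as zero on $E$ for large $N$.

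Now assume that $E/p \neq 0$. We derive a contradiction in four steps.\\

\noindent\textit{Step 1: Normalization.} Lemma \ref{Eta} gives $\HZ \wedge E/p \neq 0$, so $\MGL \wedge E/p \neq 0$ by Theorem \ref{Cobordism}(b). By (F3), there is a smooth affine $Y$ such that $F := E/p \wedge D\Sigma^{\infty}Y_{+}$ satisfies $\MGL_{*,*}(F) \neq 0$. The spectrum $F$ is compact, has a vanishing line and is killed by $p^{2}$. We have
\[
\MGL_{2q+i,q}(F) = [DF,\Sigma^{-2q-i,-q}\MGL].
\]
Since $\MGL$ has a vanishing line by Theorem \ref{Cobordism}(a), these groups vanish for all $q$ when $i$ is sufficiently negative. After shifting $F$, we may therefore assume that
\begin{equation}\label{Bottom}
\MGL_{2*+i,*}(F) = 0 \ \text{ for } i < 0, \qquad L := \MGL_{2*,*}(F) \neq 0.
\end{equation}

\noindent\textit{Step 2: The space $h(F)$ is non-zero and lives in finitely many degrees.} By (F4), $L$ vanishes in sufficiently negative degrees. If $L_{q}$ is its lowest non-zero part, then $h(F)_{q} = L_{q}/p$. This is non-zero, because $p^{2}L = 0$.

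Next put $A_{j} = \MGL/(a_{1},\dots,a_{j}) \wedge F$. By (\ref{Bottom}) and induction along the cofiber sequences $\Sigma^{2j,j}A_{j-1} \rightarrow A_{j-1} \rightarrow A_{j}$, we obtain $\pi_{2*+i,*}(A_{j}) = 0$ for $i < 0$ and $\pi_{2*,*}(A_{j}) = L/(a_{1},\dots,a_{j})L$. In the colimit, Theorem \ref{Cobordism}(b) gives
\[
(\mathbb{Z} \otimes_{\mathbb{L}} L)_{q} \cong \HZ_{2q,q}(F) = [DF,\Sigma^{-2q,-q}\HZ].
\]
The motivic cohomology of smooth schemes vanishes in negative weights and $DF$ is compact. So this group vanishes for large $q$, and the same holds for its quotient $h(F)_{q}$.\\

\noindent\textit{Step 3: A factorization.} Choose a class in some $L_{q}$ with non-zero image in $h(F)$. It comes from a map $S^{2q,q} \rightarrow W_{j} \wedge F$ for some $j$. Let
\[
\xi: C := \Sigma^{2q,q}DW_{j} \rightarrow F
\]
be the adjoint map. The spectrum $C$ is finite pure. The chosen class is the image under $\xi$ of the class of the coevaluation $S^{2q,q} \rightarrow W_{j} \wedge C \rightarrow \MGL \wedge C$. Hence $h(\xi) \neq 0$.

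Let $\iota: I \rightarrow \Sph$ be the fiber of the unit of $\MGL$, so that $\Sigma I \simeq \overline{M}$. For $N \geq 1$ and $0 \leq s \leq N$, consider the maps
\[
u_{s} = \iota^{N-s} \wedge \mathrm{id}_{I^{s}} \wedge \xi \ : \ I^{N} \wedge C \rightarrow I^{s} \wedge F.
\]
As $F$ has a vanishing line, there is an $s_{0}$ such that $[C',\Sigma^{s}F] = 0$ for all $s \geq s_{0}$ and \emph{all} finite pure spectra $C'$. Now $\Sigma^{N}I^{N} \wedge C \simeq \overline{M}^{N} \wedge C$ is the sequential colimit of the finite pure spectra $(W_{l}/\Sph)^{N} \wedge C$. So the Milnor sequence gives $[I^{N} \wedge C,F] = 0$ for $N > s_{0}$. We fix such an $N \geq 1$. Then $u_{0} = 0$.

Suppose that $u_{s} = 0$ for some $s \leq N - 1$. In the fiber sequence
\[
\Sigma^{-1}\MGL \wedge I^{s} \wedge F \rightarrow I^{s+1} \wedge F \rightarrow I^{s} \wedge F,
\]
the composite of $u_{s+1}$ with the second map is $u_{s}$. So $u_{s+1}$ lifts to the first term. The lift is an element of
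\[
[\overline{M}^{N} \wedge C,\ \Sigma^{N-1-s}\MGL \wedge \overline{M}^{s} \wedge F].
\]
The target is an $\MGL$-module, and $\overline{M}^{N} \wedge C$ and $\overline{M}^{s}$ are free. Hence this group is a product of direct sums of groups $\MGL_{2i-(N-1-s),i}(F)$. If $s \leq N - 2$, it vanishes by (\ref{Bottom}), and so $u_{s+1} = 0$. By induction, $u_{N-1} = 0$. The case $s = N - 1$ of the lifting then shows that $\mathrm{id} \wedge \xi$ factors as
\begin{equation}\label{Factor}
\overline{M}^{N} \wedge C \xrightarrow{\ v\ } \MGL \wedge \overline{M}^{N-1} \wedge F \rightarrow \overline{M}^{N} \wedge F,
\end{equation}
where the second map is induced by the projection $\MGL \rightarrow \overline{M}$.\\

\noindent\textit{Step 4: Conclusion.} Both $h(C)$ and $h(F)$ live in finitely many degrees. So for large $t$ the operator $P$ of Lemma \ref{Operator} vanishes on both. Choose $c \in h(C)$ and a linear form $\lambda: h(F) \rightarrow \Fp$ with $\lambda(h(\xi)(c)) = 1$. Consider the linear map
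\[
\overline{B}^{\otimes N} \rightarrow B \otimes \overline{B}^{\otimes (N-1)}, \qquad w \mapsto (\mathrm{id} \otimes \lambda)\big(h(v)(w \otimes c)\big).
\]
It commutes with $P$ by naturality and by Lemma \ref{Operator}(a). By (\ref{Factor}), it is a section of the projection. This contradicts Lemma \ref{Operator}(b).
\end{proof}

Theorem \ref{Line} contains Theorem 4. The next result proves Theorem 3 and completes the proof of Theorem 2.

\begin{Thm}\label{Smooth}
Assume that there is an integer $n_{0}$ such that, for every smooth affine $Y$, every stably free vector bundle of rank $\geq n_{0}$ over $X \times Y$ is extended from $Y$. Put $Z = \Sigma^{\infty}(X,x)$.
\begin{itemize}
\item[(a)] One has $Z/n = 0$ for all $n \geq 1$. In particular, $X$ has the motive of a point with $\mathbb{Z}/n\mathbb{Z}$-coefficients.
\item[(b)] If $k \subset \mathbb{C}$, then $\widetilde{H}_{*}(X(\mathbb{C}),\mathbb{Z}) = 0$.
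\item[(c)] If $X$ has the rational motive of a point, then $X$ is stably $\A^{1}$-contractible.
\end{itemize}
\end{Thm}

\begin{proof}
Let $V_{1},\dots,V_{r}$ be pointed smooth affine schemes with $V_{1} = (\Gm,1)$ and let $Y$ be smooth affine. We first show that
\begin{equation}\label{Smash}
[V_{1} \wedge \dots \wedge V_{r} \wedge X \wedge Y_{+},BGL_{n}] = \ast \quad \text{for } n \geq n_{0}.
\end{equation}
For any pointed spaces $\mathcal{V}$ and $\mathcal{W}$, the first map of the cofiber sequence $\mathcal{W} \rightarrow \mathcal{V}_{+} \wedge \mathcal{W} \rightarrow \mathcal{V} \wedge \mathcal{W}$ has a retraction. So the map $[\mathcal{V} \wedge \mathcal{W},BGL_{n}] \rightarrow [\mathcal{V}_{+} \wedge \mathcal{W},BGL_{n}]$ has trivial kernel. We apply this to each factor and use Theorem \ref{Rep}. It follows that an element of the set in (\ref{Smash}) is trivial as soon as the associated vector bundle $\mathcal{E}$ over $V_{1} \times \dots \times V_{r} \times X \times Y$ is trivial.

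By construction, $\mathcal{E}$ is trivial along $1 \in V_{1}$ and along $x \in X$. Since $K_{0}(\Gm \times U) \cong K_{0}(U)$ for every smooth $U$, the first property shows that $\mathcal{E}$ is stably free. So $\mathcal{E}$ is extended from $V_{1} \times \dots \times V_{r} \times Y$, and the second property shows that it is trivial. This proves (\ref{Smash}). The space $T$ is equivalent to a pointed smooth affine scheme, namely the complement of the diagonal in $\mathbb{P}^{1} \times \mathbb{P}^{1}$. So we may use copies of $T$ among the $V_{i}$.

Next we show that $DZ$ has a vanishing line. Let $s \geq 1$, $q \in \mathbb{Z}$ and
\[
\alpha \in (DZ)^{2q+s,q}(Y) = [Z \wedge Y_{+},S^{2q+s,q}].
\]
We have $T^{r} \wedge \Gm^{s+1} \wedge S^{2q+s,q} \simeq S^{2n-1,n}$ with $n = q + r + s + 1$. By (F1), we can choose $r$ so large that $n - 1 \geq \max(n_{0},1)$ and that $\alpha$ is represented by a pointed map
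\[
\mathcal{W} := T^{r} \wedge \Gm^{s+1} \wedge X \wedge Y_{+} \rightarrow \A^{n} \setminus 0.
\]
The fiber sequence (\ref{Fiber}) gives an exact sequence of pointed sets
\[
[S^{1} \wedge \mathcal{W},BGL_{n}] \rightarrow [\mathcal{W},\A^{n} \setminus 0] \rightarrow [\mathcal{W},BGL_{n-1}].
\]
Here $S^{1} \wedge \mathcal{W} \simeq T^{r+1} \wedge \Gm^{s} \wedge X \wedge Y_{+}$. As $s \geq 1$, both outer terms are trivial by (\ref{Smash}). Hence $\alpha = 0$.

By Theorem \ref{Line}, $\eta$ acts nilpotently on $DZ$ and every non-zero integer acts invertibly on $DZ$. By duality, the same holds for $Z$. This proves (a). If $k \subset \mathbb{C}$, complex realization shows that $\widetilde{H}_{*}(X(\mathbb{C}),\Fp) = 0$ for all primes $p$. The integral homology of $X(\mathbb{C})$ is finitely generated, so (b) follows. Finally, (a) shows that $\HZ \wedge Z \simeq \mathrm{H}\mathbb{Q} \wedge Z$. Under the hypothesis of (c) this spectrum vanishes, and Lemma \ref{Eta} gives $Z = 0$.
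\end{proof}

We end with two consequences for complex varieties.

\begin{Kor}
Let $k = \mathbb{C}$.
\begin{itemize}
\item[(a)] If $X(\mathbb{C})$ is not acyclic, then for infinitely many $n$ there are a smooth affine $Y$ and a stably free vector bundle of rank $n$ over $X \times Y$ which is not extended from $Y$.
\item[(b)] If $X$ has the integral motive of a point, then every vector bundle over $X \times Y$ is extended from $Y$, for every smooth affine $Y$. This applies to any finite product of acyclic smooth affine surfaces and Koras-Russell threefolds of the first or second kind.
\end{itemize}
\end{Kor}

\begin{proof}
Part (a) is a restatement of Theorem \ref{Smooth}(b). Over $\mathbb{C}$, a compact spectrum with zero motive vanishes (cf. \cite{B}). So the first statement of (b) follows from Theorem \ref{Polyhedra}. Acyclic surfaces have the motive of a point by \cite{As}, and the threefolds in question have it by \cite[Theorem 4.2]{HKO}. This property is stable under products.
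\end{proof}

\begin{thebibliography}{xxxxxxx}
\bibitem[ABH]{ABH} A. Asok, T. Bachmann, M. J. Hopkins, On $\mathbb{P}^{1}$-stabilization in unstable motivic homotopy theory, arXiv:2306.04631
\bibitem[AHW1]{AHW1} A. Asok, M. Hoyois, M. Wendt, Affine representability results in $\mathbb{A}^{1}$-homotopy theory I: vector bundles, Duke Math. J. 166 (2017), 1923-1953
\bibitem[AHW2]{AHW2} A. Asok, M. Hoyois, M. Wendt, Affine representability results in $\mathbb{A}^{1}$-homotopy theory II: principal bundles and homogeneous spaces, Geom. Topol. 22 (2018), 1181-1225
\bibitem[A\O]{AO} A. Asok, P. A. {\O}stv{\ae}r, $\mathbb{A}^{1}$-homotopy theory and contractible varieties: a survey, in: Homotopy Theory and Arithmetic Geometry -- Motivic and Diophantine Aspects, Lecture Notes in Math. 2292, Springer, 2021
\bibitem[As]{As} A. Asok, Motives of some acyclic varieties, Homology Homotopy Appl. 13 (2011), 329-335
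\bibitem[B]{B} T. Bachmann, On the conservativity of the functor assigning to a motivic spectrum its motive, Duke Math. J. 167 (2018), 1525-1571
\bibitem[BKWX]{BKWX} T. Bachmann, H. J. Kong, G. Wang, Z. Xu, The Chow $t$-structure on the $\infty$-category of motivic spectra, Ann. of Math. 195 (2022), 707-773
\bibitem[H]{H} M. Hoyois, From algebraic cobordism to motivic cohomology, J. Reine Angew. Math. 702 (2015), 173-226
\bibitem[HK\O]{HKO} M. Hoyois, A. Krishna, P. A. {\O}stv{\ae}r, $\mathbb{A}^{1}$-contractibility of Koras-Russell threefolds, Algebr. Geom. 3 (2016), 407-423
\bibitem[KR]{KR} M. Koras, P. Russell, Contractible threefolds and $\mathbb{C}^{*}$-actions on $\mathbb{C}^{3}$, J. Algebraic Geom. 6 (1997), 671-695
\bibitem[L]{L} H. Lindel, On the Bass-Quillen conjecture concerning projective modules over polynomial rings, Invent. Math. 65 (1981), 319-323
\bibitem[LR]{LR} H. Liu, B. Roy, Vector bundles on rational topologically contractible affine threefolds, arXiv:2607.05444
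\bibitem[M]{M} M. P. Murthy, Cancellation problem for projective modules over certain affine algebras, in: Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Inst. Fund. Res. Stud. Math. 16, 2002, 493-507
\bibitem[Ma]{Ma} H. R. Margolis, Eilenberg-Mac Lane spectra, Proc. Amer. Math. Soc. 43 (1974), 409-415
\bibitem[Mi]{Mi} J. Milnor, Introduction to algebraic $K$-theory, Ann. of Math. Studies 72, Princeton University Press, 1971
\bibitem[Mo]{Mo} F. Morel, An introduction to $\mathbb{A}^{1}$-homotopy theory, in: Contemporary Developments in Algebraic $K$-theory, ICTP Lect. Notes XV, 2004, 357-441
\bibitem[MV]{MV} F. Morel, V. Voevodsky, $\mathbb{A}^{1}$-homotopy theory of schemes, Publ. Math. IH\'ES 90 (1999), 45-143
\bibitem[NS\O]{NSO} N. Naumann, M. Spitzweck, P. A. {\O}stv{\ae}r, Motivic Landweber exactness, Doc. Math. 14 (2009), 551-593
\bibitem[Ra]{Ra} D. C. Ravenel, Localization with respect to certain periodic homology theories, Amer. J. Math. 106 (1984), 351-414
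\bibitem[Ri]{Ri} J. Riou, Dualit\'e de Spanier-Whitehead en g\'eom\'etrie alg\'ebrique, C. R. Math. Acad. Sci. Paris 340 (2005), 431-436
\bibitem[R\O]{RO} O. R\"ondigs, P. A. {\O}stv{\ae}r, Modules over motivic cohomology, Adv. Math. 219 (2008), 689-727
\bibitem[Sw]{Sw} R. G. Swan, Projective modules over Laurent polynomial rings, Trans. Amer. Math. Soc. 237 (1978), 111-120
\bibitem[Sy1]{Sy1} T. Syed, The cancellation of projective modules of rank 2 with a trivial determinant, Algebra Number Theory 15 (2021), arXiv:1902.01130
\bibitem[Sy2]{Sy2} T. Syed, Vector bundles over certain Koras-Russell threefolds of the third kind, arXiv:2603.10181
\bibitem[V]{V} V. Voevodsky, $\mathbb{A}^{1}$-homotopy theory, Doc. Math., Extra Vol. ICM I (1998), 579-604
\bibitem[W]{W} J. Wildeshaus, Weights and conservativity, Algebr. Geom. 5 (2018), 686-702
\end{thebibliography}

\end{document}
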